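\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand*\R{\mathbb{R}}
\newcommand*\D{\,\mathrm{d}}
\newcommand*\one{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\begin{document}
\title[The Strauss conjecture in high dimensions]{Gagliardo-Nirenberg inequalities across a zero set and the Strauss conjecture in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Strauss conjecture asserts that $\Box u=|u|^p$ on $\R^{1+n}$ has global solutions for small, smooth, compactly supported data whenever $p$ exceeds the Strauss exponent. It is known for $n\le 9$. For $n\ge 10$ a range of energy-supercritical powers has remained open, because the nonlinearity is not smooth. We settle all the remaining cases. Global existence holds, in the usual uniqueness class, if and only if $p$ is an even integer or $\frac n2-\frac2{p-1}<p+\frac32$. The conjecture is therefore true for $n=10$ and false for every $n\ge 11$. Existence rests on an inequality of Gagliardo-Nirenberg type, with $L^q$ ($q<\infty$) endpoint, that places more than $p$ derivatives on $|u|^p$. The counterexamples are radial, and their lifespan stays bounded as the amplitude tends to zero.
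\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns a gap in the small-data theory of the real-valued Cauchy problem
\begin{equation}\label{eq:main}
\Box u=|u|^p \quad\text{on } \R^{1+n},\qquad (u,u_t)|_{t=0}=\epsilon(f,g),\qquad f,g\in C_c^\infty(\R^n),
\end{equation}
where $\Box=\partial_t^2-\Delta$. Let $p_S(n)$ be the positive root of $(n-1)p^2-(n+1)p-2$. Following John's work in three dimensions \cite{John}, Strauss \cite{Strauss} conjectured that for $p>p_S(n)$ the solution is global once $\epsilon$ is small. Blow-up below $p_S(n)$ in high dimensions is due to Sideris \cite{Sideris}. After the contributions \cite{Glassey,Zhou,LS96}, global existence was proved in all dimensions for $p_S<p\le\frac{n+3}{n-1}$ by Georgiev, Lindblad and Sogge \cite{GLS}; see also Tataru \cite{Tataru}. The powers from there up to $\frac{n+2}{n-2}$ are covered by Lindblad and Sogge \cite{LS95}.

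Larger powers give more decay, and are often regarded as easier. However, they require control of
\[ s_c=\frac n2-\frac{2}{p-1} \]
derivatives of the solution, and the chain rule allows only about $p$ derivatives on $|u|^p$. The best result we know of is that of Shao and Wang \cite{SW}. They obtain global solutions for small data in $H^{s_c}\times H^{s_c-1}$ when
\[ s_c<p+\frac12+\frac{n-3}{2\max(n-1-p,\,n-3)}, \]
where the right side is at most $p+1$. This completes the proof of the conjecture for $n\le 9$, and leaves a range of powers undecided in every dimension $n\ge 10$.

Our nonlinear estimate is reminiscent of a principle put forward by Abbrescia and Wong \cite{AW}. When derivatives are expensive, one should not estimate a nonlinear term by placing all factors but one in $L^\infty$. One should share the derivatives among the factors through scaling-sharp Gagliardo-Nirenberg inequalities with finite exponents. In \cite{AW} a derivative costs decay. Here it costs smoothness of the nonlinearity, and there are no hyperboloidal weights.

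A familiar computation on the line shows what there is to gain. If $p<2$, the second derivative of $|u|^p$ contains the term $|u|^{p-2}(u')^2$, whose undifferentiated factor is unbounded at the zeros of $u$. But the integration by parts behind Nirenberg's inequality \cite{Nirenberg} gives
\[ \bigl\||u|^{p-2}(u')^2\bigr\|_{L^2}\le\frac{3}{2p-3}\bigl\||u|^{p-1}u''\bigr\|_{L^2} \]
as soon as $2<p+\frac12$. We will prove a general estimate of this kind and use it to reach $s_c<p+\frac32$.

It turns out that nothing more is true. For $n\ge4$ and $p\ge\frac{n+2}{n-2}$, Theorems \ref{thm:global} and \ref{thm:fail} together show that \emph{the conjecture holds for the pair $(n,p)$ if and only if}
\begin{equation}\label{eq:criterion}
p \text{ is an even integer}\qquad\text{or}\qquad s_c<p+\tfrac32 .
\end{equation}
Solutions are understood here in the scale-invariant class $L^{(n+1)(p-1)/2}_{\mathrm{loc}}$, in which they are unique and which contains all locally bounded solutions. The second alternative in \eqref{eq:criterion} always holds when $n\le10$. When $n\ge 11$ it fails exactly for
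\[ \frac{n-1-\sqrt{(n-5)^2-32}}{4}\le p\le\frac{n-1+\sqrt{(n-5)^2-32}}{4}. \]
For instance, in dimension $11$ the conjecture is false precisely for $2<p\le3$. When $s_c>p+\frac32$ we exclude even radial solutions in the sense of distributions. When $s_c>p+2$ we do so for an open set of radial data and all small $\epsilon$ (Theorem \ref{thm:open}).

The threshold has a simple heuristic explanation. If $u$ has a simple zero along a piece of an incoming light cone, then $|u|^p$ is singular along a characteristic, and it launches a wave with just under $p+\frac32$ derivatives in $L^2$. This wave focuses at the vertex, where it is supercritical if $s_c>p+\frac32$. Our proof does not track the focusing. We show instead that, for any radial solution, a weighted integral of $|u|^p$ along incoming rays depends rather smoothly on the ray. All the singularities of $|u|^p$ enter this integral with the same sign, so they cannot cancel.

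Several of our tools have antecedents. That $u\mapsto|u|$ preserves more than one derivative was found by Bourdaud and Meyer \cite{BM} and by Oswald \cite{Oswald}; Lemma \ref{lem:zero} is in the spirit of Oswald's use of linear splines. Kateb \cite{Kateb} treated $|u|^p$ with an $L^\infty$ endpoint. Cazenave, Dickstein and Weissler \cite{CDW} showed that zeros of the solution limit regularity for the heat and Schr\"odinger equations. Pineau and Taylor \cite{PT} then found sharp local thresholds for those equations, using a nonlinear estimate closely related to Proposition \ref{prop:GN}, and they discuss informally the application of their methods to wave equations. Inhomogeneous Strichartz estimates were already applied to \eqref{eq:main} in \cite{SW}.

\section{Inequalities across the zero set}\label{sec:GN}

In this section we measure the smoothness of $|u|^p$, for $p>1$ and real-valued $u$. We write $u_j=P_ju$ for the Littlewood-Paley piece at frequency $|\xi|\in[2^{j-1},2^{j+1}]$, and put $u_{\le j}=\sum_{i\le j}u_i$ and
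\[ \|u\|_{\dot B^s_{m,q}}=\bigl\|2^{js}\|u_j\|_{L^m}\bigr\|_{\ell^q_j}. \]
Sums over $R$ and $K$ run over powers of two.

\subsection{The gradient near the zero set}

A function that is nearly linear on an interval can be close to zero only on a short part of that interval. The following lemma quantifies this.

\begin{lem}\label{lem:zero}
Let $v\in C^2(\R^n)$ be bounded, and write $v'=\partial_1v$. For $1\le P<\infty$ and $\lambda>0$,
\[ \bigl\|v'\,\one_{\{|v|\le\lambda|v'|\}}\bigr\|_{L^P}\lesssim\sum_{R}\min\Bigl(1,\frac\lambda R\Bigr)^{1/P}\sup_{|y|\le R}\|v'(\cdot+ye_1)-v'\|_{L^P}. \]
\end{lem}

\begin{proof}
We work on each line parallel to $e_1$. Let $M_R(x)$ be the mean of $v'$ over the dyadic interval of length $R$ containing $x$, and let $d_R=M_{R/2}-M_R$. Then $|d_R|$ is constant on dyadic intervals of length $R$. By Jensen's inequality, $\|d_R\|_{L^P(\R^n)}$ is controlled by the supremum in the statement. Since $v$ is bounded and $C^2$, we have $v'=\sum_Rd_R$ with absolute convergence. Put
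\[ E=\{|v|\le\lambda|v'|,\ v'\ne0\},\qquad E_R=\Bigl\{x\in E:\sum_{R'<R}|d_{R'}(x)|\le\tfrac14|v'(x)|\Bigr\}. \]
Each $x\in E$ belongs to $E_R$ for all $R$ up to some largest value. Hence
\[ |v'|\one_E\le4\sum_R|d_R|\one_{E_R}. \]
It therefore suffices to show that two points $x<y$ of $E_R$ lying in one dyadic interval of length $R/2$ satisfy $y-x\lesssim\lambda$.

Let $I$ be the smallest dyadic interval containing both points, and let $c$ be its midpoint. The mean of $v'$ over $I$ is within $\frac14|v'(x)|$ of $v'(x)$, and likewise for $y$. So $v'(x)$ and $v'(y)$ have the same sign and comparable size. The interval $(x,c)$ is a disjoint union of siblings of dyadic intervals containing $x$. On each of these the mean of $v'$ is $M_{R'}(x)-d_{R'}(x)$ for some $R'<R$, which is within $\frac12|v'(x)|$ of $v'(x)$. The same holds for $[c,y)$ and $v'(y)$. Consequently
\[ (y-x)|v'(x)|\lesssim|v(y)-v(x)|\lesssim\lambda|v'(x)|.\qedhere \]
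\end{proof}

\subsection{The interpolation inequality}

\begin{prop}\label{prop:GN}
Let $1<\rho,m,q<\infty$ satisfy $\frac1\rho=\frac{p-1}{q}+\frac1m$. Suppose that $0<s<p+\frac1\rho$ and $s\ne p$, or that $p$ is an even integer and $s>0$. Then for $u\in L^q(\R^n)$,
\begin{equation}\label{eq:GN}
\bigl\||u|^p\bigr\|_{\dot B^s_{\rho,q}}\lesssim\|u\|_{L^q}^{p-1}\|u\|_{\dot B^s_{m,q}}.
\end{equation}
\end{prop}

\begin{proof}
Normalize $\|u\|_{L^q}=1$. For a sufficiently small $\kappa>0$ let
\[ c_j=\sum_i2^{-\kappa|i-j|}2^{is}\|u_i\|_{L^m}. \]
Then $c_i\le2^{\kappa|i-j|}c_j$ and $\|c\|_{\ell^q}\lesssim\|u\|_{\dot B^s_{m,q}}$. Fix $j$, and put $h=2^{-j}$ and $v=u_{\le j}$. By H\"older's inequality,
\[ \bigl\||u|^p-|v|^p\bigr\|_{L^\rho}\lesssim\|u-v\|_{L^m}\lesssim h^sc_j. \]
Fix an integer $k>\max(s,p)+1$. The norm $\|P_jF\|_{L^\rho}$ is controlled by the $k$th differences of $F$ with step $h$ in the coordinate directions. So it is enough to prove
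\begin{equation}\label{eq:goal}
\bigl\|\Delta^k_{he_1}|v|^p\bigr\|_{L^\rho}\lesssim h^sc_j .
\end{equation}

For $\theta\in[0,1]$ define $m_\theta$ by $\frac1{m_\theta}=\frac{1-\theta}q+\frac\theta m$, so that
\begin{equation}\label{eq:interp}
\|u_i\|_{L^{m_\theta}}\lesssim(2^{-is}c_i)^\theta .
\end{equation}
Let $a_i(x)=h^i\sup_{|y|\le kh}|\partial_1^iv(x+ye_1)|$. This is bounded by a multiple of the average of $h^i|\partial_1^iv|+h^{i+1}|\partial_1^{i+1}v|$ over the same segment. Bernstein's inequality and \eqref{eq:interp} now give the Gagliardo-Nirenberg bounds
\begin{equation}\label{eq:ai}
\|a_0\|_{L^q}\lesssim1,\qquad\|a_i\|_{L^{m_\theta}}\lesssim(h^sc_j)^\theta\quad\text{if }\theta(s+\kappa)<i .
\end{equation}

Put $A=a_1+\dots+a_k$ and $B=a_2+\dots+a_k$, and note that $a_1\le h|v'|+kB$. We claim that
\begin{equation}\label{eq:pointwise}
\begin{split}
\bigl|\Delta^k_{he_1}|v|^p\bigr|\lesssim{}&\sum_{1\le l\le p}\ \sum_{i_1+\dots+i_l=k}a_0^{p-l}a_{i_1}\cdots a_{i_l}+A^{p-1}B\\
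&+\sum_{K\ge1}K^{p-k}|hv'|^p\,\one_{\{|v|\le Kh|v'|\}},
\end{split}
\end{equation}
where $i_1,\dots,i_l\ge1$. If $p$ is an even integer, the first sum alone suffices, by the Leibniz rule. In general, suppose first that $|v(x)|>2kA(x)$. Then $|v|$ is comparable to $|v(x)|$ on the segment, and the chain rule bounds the left side by a sum of terms $|v|^{p-l}a_{i_1}\cdots a_{i_l}$ with $1\le l\le k$. Those with $l\le p$ belong to the first sum. Those with $p<l<k$ have an index at least $2$, and are $O(A^{p-1}B)$. The one with $l=k$ is $O(A^{p-1}B+|v|^{p-k}|hv'|^k)$, which is acceptable. Suppose next that $|v(x)|\le2kA(x)$, so that the left side is $O(A^p)$. Either $B\ge h|v'|$, and then $A\lesssim B$, or else $|v|\lesssim A\lesssim h|v'|$. This proves \eqref{eq:pointwise}.

For the first sum in \eqref{eq:pointwise}, use H\"older's inequality and \eqref{eq:ai} with $\theta=i_1/k,\dots,i_l/k$. For $A^{p-1}B$, use $\theta=\frac1{p+1}$ on $A$ and $\theta=\frac2{p+1}$ on $B$, which is allowed because $s<p+1$. Both contributions are $O(h^sc_j)$ in $L^\rho$.

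For the last sum let $P=p\rho=m_{1/p}$. If $s<p$, we simply apply \eqref{eq:ai} to $a_1$ with $\theta=1/p$. If $s>p$, then $\alpha=\frac sp-1$ lies in $(0,\frac1P)$. Writing $c(2^{-i})=c_i$, we get from \eqref{eq:interp} that
\[ \sup_{|y|\le R}\|v'(\cdot+ye_1)-v'\|_{L^P}\lesssim\sum_i\min(1,2^iR)\,2^{-i\alpha}c_i^{1/p}\lesssim R^\alpha c(R)^{1/p}. \]
Since $0<\alpha<\frac1P$, Lemma \ref{lem:zero} yields
\[ \bigl\|v'\one_{\{|v|\le Kh|v'|\}}\bigr\|_{L^P}\lesssim(Kh)^\alpha c(Kh)^{1/p}. \]
The last sum in \eqref{eq:pointwise} therefore has $L^\rho$ norm $\lesssim h^sc_j\sum_{K\ge1}K^{s+\kappa-k}$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{A one-sided inequality}

The next result says that, when $p$ is not an even integer, the leading singularity of $|v|^p$ has a definite sign.

\begin{prop}\label{prop:sign}
Suppose $p$ is not an even integer. There is a real function $\varphi\in L^1(\R)$ such that, for all $\sigma\in(p,p+1)$, $v\in C^\sigma(\R)$ and $h>0$,
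\begin{align}
\int v(h\tau)\varphi(\tau)\D\tau&=O\bigl(h^\sigma\|v\|_{C^\sigma}\bigr),\label{eq:smooth}\\
\int|v(h\tau)|^p\varphi(\tau)\D\tau&=|hv'(0)|^p\exp\Bigl(-\Bigl|\frac{v(0)}{hv'(0)}\Bigr|^2\Bigr)+O\bigl(h^\sigma\|v\|^p_{C^\sigma}\bigr).\label{eq:sign}
\end{align}
The main term in \eqref{eq:sign} is read as zero if $v'(0)=0$.
\end{prop}

\begin{proof}
Away from the origin, the Fourier transform of $|\tau|^p$ is $C_p|\xi|^{-p-1}$, where $C_p=-2\Gamma(p+1)\sin(\pi p/2)\ne0$. Let $\varphi=C_p^{-1}|D|^{p+1}e^{-\tau^2}$. This function is even, and
\begin{equation}\label{eq:moments}
|\varphi(\tau)|\lesssim(1+|\tau|)^{-p-2},\qquad\int\tau^j\varphi(\tau)\D\tau=0\quad\text{for integers }0\le j<p+1.
\end{equation}
Taylor's theorem gives \eqref{eq:smooth}. We also have
\begin{equation}\label{eq:gauss}
\int|a+\tau|^p\varphi(\tau)\D\tau=e^{-a^2}.
\end{equation}
Indeed, the Fourier transforms of the two sides agree away from the origin, so the two sides differ by a polynomial. Subtracting from $|a+\tau|^p$ its Taylor polynomial in $\tau$ of degree $\lceil p\rceil$, and using \eqref{eq:moments}, we see that the left side is $O(|a|^{-1}\log|a|)$ at infinity. So the polynomial is zero.

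Now let $\|v\|_{C^\sigma}=1$ and $L(t)=v(0)+v'(0)t$. With $F(y)=|y|^p$, write
\[ |v|^p-|L|^p=(v-L)G,\qquad G=\int_0^1F'\bigl(L+\theta(v-L)\bigr)\D\theta . \]
Expanding $F'$ about $v(0)$ and $v$ about $0$ gives $G=Q_1+O(|t|^{p-1})$ for $|t|\le1$, where $Q_1$ is a polynomial with bounded coefficients. Moreover $v-L=O(|t|^{\min(2,\sigma)})$, and $\min(2,\sigma)+p-1\ge\sigma$. Hence
\[ |v|^p-|L|^p=Q_2+O(|t|^\sigma) \]
for $|t|\le1$, where $Q_2$ is the Taylor polynomial of $(v-L)Q_1$ of degree $\lfloor\sigma\rfloor$. The same formula holds for $|t|\ge1$, since there every term is $O(|t|^\sigma)$. Integrating against $\varphi$ and using \eqref{eq:moments} and \eqref{eq:gauss} proves \eqref{eq:sign}.
\end{proof}

\section{Linear estimates}\label{sec:linear}

From now on we assume $n\ge4$ and $p\ge\frac{n+2}{n-2}$, and we set
\[ \nu=\frac{n-1}2,\qquad\gamma=\frac2{p-1},\qquad q=\frac{n+1}{\gamma}=\frac{(n+1)(p-1)}2 . \]
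Note that $\frac1q\le\frac{n-2}{2(n+1)}$. We write $\Box^{-1}$ for the solution operator with zero data at $t=0$.

\subsection{General waves}

We use the following case of a theorem of Foschi \cite[Theorem 1.4]{Foschi}, applied to the half-wave group at unit frequency, which has dispersive decay $|t|^{-\nu}$. Let $1<q,\tilde q<\infty$ and $2<m,\tilde m<\infty$ satisfy
\begin{gather}
\frac1q<(n-1)\Bigl(\frac12-\frac1m\Bigr),\qquad\frac1{\tilde q}<(n-1)\Bigl(\frac12-\frac1{\tilde m}\Bigr),\label{eq:F1}\\
\frac1q+\frac1{\tilde q}=\nu\Bigl(1-\frac1m-\frac1{\tilde m}\Bigr)<1,\qquad\frac{n-3}m<\frac{n-1}{\tilde m},\qquad\frac{n-3}{\tilde m}<\frac{n-1}m.\label{eq:F2}
\end{gather}
Then $\Box^{-1}P_0$ is bounded from $L^{\tilde q'}_tL^{\tilde m'}_x$ to $L^q_tL^m_x$.

We choose the exponents so that the second inequality in \eqref{eq:F1} is nearly an equality. For small $\eta>0$ put
\begin{equation}\label{eq:exponents}
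\frac1m=\frac12-\frac1{n+1}-\frac1{(n-1)q}+\eta,\qquad\frac1\rho=\frac1m+\frac2{n+1},\qquad s=\frac nm-\frac nq .
\end{equation}
A direct computation gives
\begin{equation}\label{eq:numerology}
\frac1\rho=\frac{p-1}q+\frac1m,\qquad s-\frac1\rho=s_c-\frac32+(n-1)\eta .
\end{equation}
Also $s>0$, because
\[ \frac1m-\frac1q>\frac{n-1}{2(n+1)}-\frac{n}{(n-1)q}\ge\frac1{2(n^2-1)} . \]
Let $X=L^q([0,\infty);\dot B^s_{m,q})$. By the Sobolev embedding $\dot B^s_{m,q}\subset L^q$, the $X$ norm controls the $L^q_{t,x}$ norm.

\begin{prop}\label{prop:linear}
If $\eta$ is small, then every free wave with data in $C_c^\infty$ belongs to $X$, and
\[ \|\Box^{-1}F\|_X\lesssim\|F\|_{L^{q/p}_t\dot B^s_{\rho,q}}. \]
\end{prop}

\begin{proof}
Take $\tilde q'=q/p$ and $\tilde m'=\rho$. Then $\frac1{\tilde q}=\frac{n-1}{n+1}-\frac1q>0$, and the first condition in \eqref{eq:F2} holds. Both conditions in \eqref{eq:F1} hold, since
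\[ (n-1)\Bigl(\frac12-\frac1m\Bigr)=\frac1q+\frac{n-1}{n+1}-(n-1)\eta,\qquad(n-1)\Bigl(\frac12-\frac1{\tilde m}\Bigr)=\frac1{\tilde q}+(n-1)\eta. \]
The remaining two conditions can be checked at $\eta=0$. There $\tilde m<m$, and
\[ \frac{n-1}m-\frac{n-3}{\tilde m}=1-\frac2{n+1}-\frac{2(n-2)}{(n-1)q}>\frac1{n+1}. \]
Rescaling Foschi's estimate gives $\|\Box^{-1}F_j\|_{L^q_tL^m_x}\lesssim\|F_j\|_{L^{q/p}_tL^\rho_x}$ uniformly in $j$, because $n(\frac1\rho-\frac1m)+\frac{p-1}q=2$. We multiply by $2^{js}$, sum in $\ell^q$, and apply Minkowski's inequality.

For a free wave $u^0$ with data in $C_c^\infty$, the dispersive and Bernstein inequalities give, for every $N$,
\[ \|P_ju^0(t)\|_{L^m}\lesssim2^{j(n-1-\frac nm)}(1+2^j)^{-N}(1+2^jt)^{-(n-1)(\frac12-\frac1m)}. \]
By \eqref{eq:F1}, $2^{js}\|P_ju^0\|_{L^q_tL^m_x}\lesssim2^{j(n-1-\gamma)}(1+2^j)^{-N}$. This is summable, as $\gamma\le\frac{n-2}2$.
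\end{proof}

\subsection{Radial waves near the axis}

For radial waves we use the classical device of treating $r=|x|$ as the evolution variable. Fix $T_0<T_1$ and let
\[ \mathcal T=\{(t,r):r>0,\ T_0+r\le t\le T_1-r\}. \]
For a function $w$ on $\mathcal T$, we denote by $\|w\|_{\sigma,r}$ the $C^\sigma$ norm of $\tau\mapsto w(r\tau,r)$ on its interval of definition.

\begin{prop}\label{prop:side}
Let $\mu>1$, and let $\omega$ be a bounded nondecreasing function. Suppose that $\psi_{rr}-\psi_{tt}=H$ in the sense of distributions in the interior of $\mathcal T$, and that for all $t_0$ and $R>0$,
\begin{equation}\label{eq:boxes}
\iint_{\mathcal T\cap\{|t-t_0|\le R,\ R/2\le r\le R\}}\bigl(|H|+r^{-2}|\psi|\bigr)\D t\D r\lesssim\omega(R)R^\mu .
\end{equation}
Then $\psi$ is continuous and $|\psi|\lesssim\omega(r)r^\mu$. Suppose in addition that $H$ is continuous and $\|H\|_{\sigma,r}\lesssim\omega(r)r^{\mu-2}$ for some $0\le\sigma<\mu-1$. Then $\psi\in C^1$,
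\begin{equation}\label{eq:char}
(\psi_r\pm\psi_t)(t,r)=\int_0^rH\bigl(t\pm(r-r'),r'\bigr)\D r',
\end{equation}
and $\|\psi\|_{\sigma+1,r}\lesssim\omega(r)r^\mu$.
\end{prop}

\begin{proof}
Define
\[ \Psi(t,r)=\frac12\int_0^r\int_{|t'-t|\le r-r'}H(t',r')\D t'\D r'. \]
The part of the domain where $2^{-i-1}r\le r'\le2^{-i}r$ is covered by $O(2^i)$ of the boxes in \eqref{eq:boxes}. Since $\mu>1$, the integral converges absolutely, $\Psi$ is continuous, and $|\Psi|\lesssim\omega(r)r^\mu$.

The difference $\psi-\Psi$ solves the free wave equation in one dimension. After mollification in $t$ it has the form $A(t+r)+B(t-r)$ with $A$ and $B$ smooth, and the mean of its absolute value over $R/2\le r\le R$ is $O(R^\mu)$. As $\mu>1$, it vanishes at $r=0$ together with its $r$-derivative, and so it vanishes identically. Thus $\psi=\Psi$.

Differentiating this formula gives \eqref{eq:char}. Finally, \eqref{eq:char} implies
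\[ \|\psi_t\|_{\sigma,r}\lesssim\int_0^r\Bigl(\frac r{r'}\Bigr)^\sigma\|H\|_{\sigma,r'}\D r'\lesssim\omega(r)r^{\mu-1}.\qedhere \]
\end{proof}

\section{Application to the Strauss conjecture}\label{sec:strauss}

A \emph{weak solution} of \eqref{eq:main} on $[0,T)$ is a function $u\in L^p_{\mathrm{loc}}([0,T)\times\R^n)$ such that
\[ \iint\bigl(u\,\Box\zeta-|u|^p\zeta\bigr)\D x\D t=\epsilon\int\bigl(g\zeta-f\zeta_t\bigr)\big|_{t=0}\D x \]
for all $\zeta\in C_c^\infty([0,T)\times\R^n)$. We call it \emph{strong} if $u\in L^q_{\mathrm{loc}}([0,T)\times\R^n)$. Every locally bounded solution, and in particular every classical solution, is strong.

We recall why strong solutions are unique (compare \cite{LS95}). Let $q_0=\frac{2(n+1)}{n-1}\le q$. Strichartz's inequality \cite{Strichartz} states that $\Box^{-1}$ maps $L^{q_0'}_{t,x}$ to $L^{q_0}_{t,x}$. Together with H\"older's inequality it gives
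\begin{equation}\label{eq:lip}
\bigl\|\Box^{-1}(|u|^p-|w|^p)\bigr\|_{L^{q_0}}\lesssim\bigl(\|u\|_{L^q}+\|w\|_{L^q}\bigr)^{p-1}\|u-w\|_{L^{q_0}}.
\end{equation}
By finite speed of propagation this also holds on time slabs of a backward light cone, and uniqueness follows by taking the slabs thin. In particular, \emph{a strong solution with radial data is radial}.

\subsection{Global existence using the Gagliardo-Nirenberg estimate}

\begin{thm}[Global existence below the threshold]\label{thm:global}
Let $n\ge4$ and $p\ge\frac{n+2}{n-2}$. Suppose that $s_c<p+\frac32$, or that $p$ is an even integer. Then for all $f,g\in C_c^\infty(\R^n)$ there is $\epsilon_0>0$ such that, for $0<\epsilon<\epsilon_0$, problem \eqref{eq:main} has a unique global strong solution. It satisfies $\|u\|_{L^q([0,\infty)\times\R^n)}\lesssim\epsilon$.
\end{thm}

\begin{proof}
By \eqref{eq:numerology}, we can choose a small $\eta$ for which Propositions \ref{prop:GN} and \ref{prop:linear} both apply. They give
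\[ \bigl\|\Box^{-1}|u|^p\bigr\|_X\lesssim\|u\|_{L^q_{t,x}}^{p-1}\|u\|_X\lesssim\|u\|_X^p . \]
Let $u^0\in X\cap L^{q_0}$ be the free wave with data $(f,g)$. The set of $u\in L^{q_0}$ with $\|u\|_X\le2\epsilon\|u^0\|_X$ is complete in the $L^{q_0}$ metric, by Fatou's lemma. For small $\epsilon$ the map $u\mapsto\epsilon u^0+\Box^{-1}|u|^p$ preserves this set, and it is a contraction by \eqref{eq:lip}.
\end{proof}

\begin{rmk}
The inequality $s_c<p+\frac32$ can be written as $n<5+2(p-1)+\frac4{p-1}$. The right side has minimum $5+4\sqrt2$, which lies between $10$ and $11$. With the results for $p\le\frac{n+2}{n-2}$ recalled in the introduction, Theorem \ref{thm:global} therefore proves the Strauss conjecture for $n=10$.
\end{rmk}

\subsection{A constraint on radial solutions}

For the rest of the paper $p$ is not an even integer, and
\[ \delta=s_c-p-\tfrac32\ge0,\qquad\mu=\nu-\gamma=p+1+\delta . \]
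Let $\mathcal D$ be the space of pairs of smooth radial functions supported in $\{1\le r\le2\}$. If $u$ is a radial solution, then $\psi=r^\nu u$ satisfies
\begin{equation}\label{eq:radial}
\psi_{rr}-\psi_{tt}=H,\qquad H=\nu(\nu-1)r^{\nu-2}u-r^\nu|u|^p\qquad(r>0).
\end{equation}

In the exterior region $\{0\le t<r\}$, weak solutions behave well. There $H\in L^1_{\mathrm{loc}}$, so $\psi$ is given by d'Alembert's formula and is continuous. By Gr\"onwall's inequality it is determined, in each characteristic triangle, by the data on the base. The formula gains one derivative, and
\begin{equation}\label{eq:holder}
\bigl\||w|^p\bigr\|_{C^\sigma}\lesssim\|w\|^p_{C^\sigma}\qquad(0\le\sigma<p).
\end{equation}
Hence $u$ is locally $C^\sigma$ in this region for every $\sigma<p+1$, and it is $C^\infty$ in any such triangle on which it has no zeros.

The next proposition, which assumes no smallness, says that a solution cannot survive until an incoming ray reaches the axis if its zero set clings to that ray.

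\begin{prop}\label{prop:constraint}
Let $u$ be a radial weak solution on $[0,2)$ with data in $\mathcal D$. Let $z_0\in(1,2)$ satisfy $u(0,z_0)\ne0$, and define
\[ \mathcal N(h)=\int_{z_0/2}^{z_0}\bigl(|u_t|^p\,\one_{\{|u|\le h|u_t|\}}\bigr)(z_0-r,r)\D r . \]
\begin{enumerate}
\item If $\delta>0$, then $\mathcal N(h)=O(h^\alpha)$ as $h\to0$, for every $0<\alpha<\min(1,\delta)$.
\item If $\delta=0$ and $u$ is strong, then $\mathcal N(h)\to0$ as $h\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{An a priori bound.} Since the data vanish near the axis, we can solve \eqref{eq:radial} backwards for a short time by Picard iteration. This extends $u$ to a radial distributional solution on $(2T_0,2)\times\R^n$ for some $T_0<0$. Fix $T_1\in(z_0,2)$.

Let $\zeta\ge0$ be a cutoff adapted to a space-time ball of radius $R$ within this slab. Following the test function method \cite{MP}, we test the equation with $\zeta^{2p'}$ and obtain
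\[ \iint|u|^p\zeta^{2p'}\lesssim R^{-2}\iint|u|\zeta^{2p'-2}\lesssim R^{-2+\frac{n+1}{p'}}\Bigl(\iint|u|^p\zeta^{2p'}\Bigr)^{1/p}. \]
Thus $\iint|u|^p\zeta^{2p'}\lesssim R^{n+1-p\gamma}$. Write $Q(t_0,R)$ for the set where $T_0\le t\le T_1$, $|t-t_0|\le R$ and $|x|\le R$. It follows that the nondecreasing function
\[ \omega(R)=R+\sup_{0<R'\le R}\ \sup_{t_0}\Bigl((R')^{p\gamma-n-1}\iint_{Q(t_0,R')}|u|^p\D x\D t\Bigr)^{1/p} \]
is bounded on bounded intervals. If $u$ is strong, then $\omega(R)\to0$ as $R\to0$, by H\"older's inequality and the identity $q\gamma=n+1$.

\textbf{Regularity near the axis.} Since $p\gamma=\gamma+2$, the functions $\psi$ and $H$ in \eqref{eq:radial} satisfy \eqref{eq:boxes}. By Proposition \ref{prop:side}, $u$ is continuous on $\mathcal T$, and the estimate
\begin{equation}\label{eq:reg}
\|u\|_{\sigma,r}\lesssim\omega(r)r^{-\gamma}
\end{equation}
holds for $\sigma=0$. Suppose it holds for some $\sigma<p$. Then $\|H\|_{\sigma,r}\lesssim\omega(r)r^{\mu-2}$ by \eqref{eq:holder}. Since $p\le\mu-1$, Proposition \ref{prop:side} gives \eqref{eq:reg} for $\sigma+1$, and hence for all smaller exponents. After finitely many steps we have \eqref{eq:reg} for any given $\sigma<p+1$.

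\textbf{Integration along incoming rays.} Because $u(0,z_0)\ne0$, we can choose $r_1<z_0$ so that $u$ is smooth and nonzero near the segment $\{(z_0-r,r):r_1\le r\le z_0\}$. The sets $\mathcal T$ and $\{t<r\}$ overlap, and together they cover the rays $t+r=z$ for $z$ near $z_0$. From \eqref{eq:char} and the equation $(\partial_r-\partial_t)(\psi_r+\psi_t)=H$ we get
\begin{equation}\label{eq:ray}
\int_0^{r_1}H(z-r,r)\D r=(\psi_r+\psi_t)(z-r_1,r_1).
\end{equation}
The right side is a smooth function of $z$ near $z_0$.

Take a cutoff $\chi\ge0$ with small support, equal to $1$ near $z_0$, all of whose positive powers are smooth. Put $w_r(z)=\chi(z)u(z-r,r)$. Multiplying \eqref{eq:ray} by $-\chi^p$, we see that
\begin{equation}\label{eq:ray2}
\int_0^{r_1}\bigl(r^\nu|w_r|^p-\nu(\nu-1)r^{\nu-2}\chi^{p-1}w_r\bigr)\D r\in C_c^\infty(\R).
\end{equation}
Fix $\sigma=p+\alpha$ with $0<\alpha<1$. By \eqref{eq:reg} and the exterior regularity,
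\[ \|w_r(z_0+r\,\cdot)\|_{C^\sigma(\R)}\lesssim\omega(r)r^{-\gamma}\qquad(0<r\le r_1). \]

\textbf{The sign of the singularities.} Evaluate \eqref{eq:ray2} at $z=z_0+h\tau$ and integrate against $\varphi(\tau)$. By \eqref{eq:smooth}, the result is $O(h^\sigma)$. For $r\le h$ we bound the integrand directly by $O(\omega(r)r^{\mu-2})$. For $r>h$ we apply Proposition \ref{prop:sign} with $h/r$ in place of $h$, using \eqref{eq:sign} on the first term and \eqref{eq:smooth} on the second. This gives
\[ h^p\int_h^{r_1}r^\nu|u_t|^p\exp\Bigl(-\Bigl|\frac u{hu_t}\Bigr|^2\Bigr)\D r\lesssim h^\sigma+\int_0^{r_1}\omega(r)r^{\mu-2}\min\Bigl(1,\frac hr\Bigr)^\sigma\D r, \]
where $u$ and $u_t$ are evaluated at $(z_0-r,r)$. For small $h$, the range $r_1\le r\le z_0$ does not contribute to $\mathcal N(h)$. Hence
\[ \mathcal N(h)\lesssim h^\alpha+\int_0^{r_1}\omega(r)\,r^\delta\min\Bigl(\Bigl(\frac rh\Bigr)^p,\Bigl(\frac hr\Bigr)^\alpha\Bigr)\frac{\mathrm{d}r}r . \]
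If $\alpha<\delta$, the integral is $O(h^\alpha)$. If $\delta=0$ and $\omega(r)\to0$ as $r\to0$, we substitute $r=hr'$, and the integral tends to zero by dominated convergence.
\end{proof}

\subsection{The counterexamples}

It remains to violate the constraint with smooth data. We prescribe the zeros on a ray and solve a characteristic problem back to $t=0$.

\begin{lem}\label{lem:data}
Let $I\subset(1,2)$ be an open interval. There exist $z_0\in I$ and $\ell>0$, and data in $\mathcal D$ supported in $I$ and arbitrarily small in any given $C^k$ norm, with the following property. Every radial weak solution on $[0,2)$ whose data lie in $\mathcal D$ and agree with these on $I$ satisfies $u(0,z_0)\ne0$ and
\[ u=0,\quad u_t\ne0\qquad\text{on }\{t+r=z_0,\ \ell/4\le t\le\ell/2\}. \]
\end{lem}

\begin{proof}
Choose $z_0$ and a small $\ell$ with $[z_0-\ell,z_0]\subset I$. We use the null coordinates $\xi=t+r-z_0$ and $y=t-r+z_0$ on the square $[-\ell,0]\times[0,\ell]$. For $0<\lambda\le1$ and $\psi=\lambda\phi$, equation \eqref{eq:radial} reads
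\[ \phi_{\xi y}=N,\qquad N=\tfrac14\bigl(\lambda^{p-1}r^{-\nu(p-1)}|\phi|^p-\nu(\nu-1)r^{-2}\phi\bigr). \]
Let $\beta(y)=\exp(-1/(\ell/2-y))$ for $y<\ell/2$, and $\beta(y)=0$ otherwise. Consider
\begin{equation}\label{eq:goursat}
\phi(\xi,y)=\beta(y)-\xi+\int_0^\xi\!\int_0^yN\D y'\D\xi'.
\end{equation}
If $\ell$ is small, the contraction principle gives a $C^1$ solution with $|\phi|\le2$ and $|\phi_\xi+1|\le\frac12$, for every $\lambda$. Thus $\phi$ is comparable to $\beta(y)+|\xi|$.

We claim that for all $k\ge0$ and $\theta\in(0,1)$, uniformly in $\lambda$,
\[ |\partial_y^k\phi|\lesssim\phi^{1-\theta}\qquad\text{on }\{\xi<0\}. \]
This is clear for $k=0$. If it holds up to order $k$, the chain rule shows that $|\partial_y^k(\phi^p)|\lesssim\phi^{p-k\theta}$, so $\partial_y^kN$ is bounded. Then
\[ \partial_y^{k+1}\phi=\beta^{(k+1)}+\int_0^\xi\partial_y^kN\D\xi'=O(\beta^{1-\theta}+|\xi|), \]
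which closes the induction.

On the half $\{0\le y\le-\xi\}$ of the square, $\phi$ is bounded below, so $N$ is a smooth function of $(r,\phi)$. There the pure $\xi$-derivatives of $\phi$ are bounded by induction from $\phi_\xi=-1+\int_0^yN\D y'$, and the mixed ones from $\phi_{\xi y}=N$. So $\phi$ is bounded in every $C^k$ on this triangle, uniformly in $\lambda$. Its hypotenuse is $\{t=0,\ z_0-\ell\le r\le z_0\}$, where $u=\lambda r^{-\nu}\phi$ therefore has smooth Cauchy data of size $O(\lambda)$ in every $C^k$. We extend them to functions supported in $I$ with the same property, and take $\lambda$ small.

The other half of the square is the characteristic triangle over this interval, so any solution as in the statement equals $\lambda r^{-\nu}\phi$ there. On $\xi=0$ we have $t=y/2$ and $\phi=\beta$, and $\phi_t=\phi_\xi\ne0$ for $y\ge\ell/2$.
\end{proof}

\begin{thm}[Failure at and above the threshold]\label{thm:fail}
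Suppose that $p$ is not an even integer and $s_c\ge p+\frac32$. Let $(\epsilon_j)$ be any sequence of positive numbers, for instance one tending to zero. There is a single pair $(f,g)\in\mathcal D$ such that, for every $j$, problem \eqref{eq:main} with $\epsilon=\epsilon_j$ has no strong solution on $[0,2)$. If $s_c>p+\frac32$, it has no radial weak solution on $[0,2)$.
\end{thm}

\begin{proof}
Take disjoint open intervals $I_j\subset(1,2)$. Let $(f_j,g_j)$ be data given by Lemma \ref{lem:data} for $I_j$, with $C^j$ norm at most $2^{-j}\epsilon_j$. Then
\[ (f,g)=\sum_j\epsilon_j^{-1}(f_j,g_j) \]
belongs to $\mathcal D$, and $\epsilon_j(f,g)=(f_j,g_j)$ on $I_j$. For any radial weak solution with these data, the lemma provides a ray on which $\mathcal N(h)$ has a positive lower bound independent of $h$. Since strong solutions are radial, both assertions follow from Proposition \ref{prop:constraint}.
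\end{proof}

These data are finely tuned. If $s_c>p+2$, which happens for an interval of powers in each dimension $n\ge12$, a single tangency is enough.

\begin{thm}[Stable failure]\label{thm:open}
Suppose that $p$ is not an even integer and $s_c>p+2$. There is a nonempty open set of pairs $(f,g)\in\mathcal D$ such that, for all sufficiently small $\epsilon>0$, problem \eqref{eq:main} has no strong solution and no radial weak solution on $[0,2)$.
\end{thm}

\begin{proof}
Let $u^0$ be the free wave with data $(f,g)$, and let $Y=\partial_r-\partial_t$. We require a point $(t_0,r_0)$ with $0<t_0<r_0$ and $f(t_0+r_0)\ne0$ at which
\[ u^0=Yu^0=0,\qquad Y^2u^0\ne0,\qquad u^0_t\ne0 . \]
By the implicit function theorem this is an open condition on the data. To see that it can be met, solve the linear problem \eqref{eq:goursat} with $\lambda=0$ and $\beta=(y-\ell/2)^2$.

Near $(t_0,r_0)$, the zero set of $u^0$ is a graph $t+r=Z(r)$, and $Z$ has a strict local extremum at $r_0$. Suppose $u$ is a radial weak solution on $[0,2)$. By d'Alembert's formula and exterior uniqueness, $u/\epsilon=u^0+O(\epsilon^{p-1})$ in $C^1$ near $(t_0,r_0)$. For small $\epsilon$ the zero set of $u$ is therefore a nearby graph, which also has a local extremum. At that point $u=Yu=0$ and $u_t\ne0$, and the value $z_0$ of $t+r$ satisfies $f(z_0)\ne0$.

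Since $u$ is $C^2$ there, $|u|\le h|u_t|$ on a piece of the ray $t+r=z_0$ of length at least a constant times $h^{1/2}$. Thus $\mathcal N(h)\gtrsim h^{1/2}$ as $h\to0$. As $\delta>\frac12$, this contradicts Proposition \ref{prop:constraint}.
\end{proof}

\begin{rmk}
We close with the scope of these results. They are consistent with \cite{GLS}: the infimum of the powers for which small solutions are global is still $p_S(n)$. What fails for $n\ge11$ is that these powers form a half-line. Our non-existence argument says nothing about weak solutions that are neither radial nor strong, and at the endpoint $s_c=p+\frac32$ it excludes only strong solutions. It also uses the sign of $|u|^p$ twice, in the a priori bound and in Proposition \ref{prop:sign}, so it does not apply to $\pm|u|^{p-1}u$. The proof of Theorem \ref{thm:global} does apply to those nonlinearities, with odd integers in place of even ones.
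\end{rmk}

\end{document}
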